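\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}^2}
\newcommand{\K}{\mathcal K}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\pr}{pr}
\newcommand{\p}[1]{\bigskip \noindent \emph{#1}.}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\title{Actions of braid groups on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every area-preserving smooth action of the braid group on $n$ strands on the 2-sphere has cyclic image when $n$ is at least 12. The same holds for real-analytic actions, with no assumption on area. We also show that no finite-index subgroup of the mapping class group, or of the Torelli group, of a closed surface of genus at least 3 has a faithful area-preserving smooth action on the sphere. Franks and Handel had reduced the statement for mapping class groups of genus at least 4 to a conjecture of Ivanov; our proof does not use that conjecture.
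\end{abstract}

\maketitle

\section{Introduction}

Let $B_n$ be the braid group on $n$ strands. Let $\Diff(S^2)$ be the group of orientation-preserving $C^\infty$ diffeomorphisms of the sphere, and let $\Ham(S^2)$ be the subgroup that preserves a fixed area form. A basic problem in the Zimmer program is to decide which groups embed in $\Ham(S^2)$. The known obstructions for lattices and mapping class groups come from distortion, from torsion, or from the finiteness of abelianizations of finite-index subgroups. None of these applies to $B_n$. It is torsion free, its cyclic subgroups are undistorted, and it has a finite-index subgroup that maps onto a nonabelian free group. Right-angled Artin groups have similar features, and Kapovich showed that all of them embed in $\Ham(S^2)$ \cite{kapovich}. We show that large braid groups have only the obvious actions.

\p{Statement of the main theorem} Any diffeomorphism $f$ gives an action of $B_n$ in which each standard generator $\sigma_i$ acts by $f$. These are the actions with cyclic image.

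\begin{theorem}\label{thm:main}
Let $n \geq 12$, and let $\rho : B_n \to \Diff(S^2)$ be a homomorphism. Suppose that either
\begin{enumerate}
\item the image of $\rho$ lies in $\Ham(S^2)$, or
\item the image of $\rho$ consists of real-analytic diffeomorphisms.
\end{enumerate}
Then $\rho$ has cyclic image.
\end{theorem}

\p{The hypotheses} Some lower bound on $n$ is needed, since $B_4$ maps onto the rotation group of the cube. We do not know what happens for $5 \leq n \leq 11$. Some regularity is needed as well. Being left-orderable, $B_n$ acts faithfully by homeomorphisms on $\R$, hence on $\R^2$ and on $S^2$.

\p{Surfaces with boundary} Let $\Mod(S)$ be the mapping class group of a compact, connected, orientable surface $S$, where the boundary is fixed pointwise. Actions of $\Mod(S)$ on the sphere have been ruled out for closed $S$ by using finite subgroups. When $S$ has boundary there are no nontrivial finite subgroups, but Theorem~\ref{thm:main} still applies.

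\begin{corollary}\label{cor:boundary}
Let $S$ have genus at least $5$ and any number of boundary components. Every homomorphism $\Mod(S) \to \Diff(S^2)$ that is area-preserving or real-analytic is trivial.
\end{corollary}

\p{Subgroups of finite index} We prove Theorem~\ref{thm:main} by studying the image of the center of $B_n$. The same analysis restricts the center of any subgroup of $\Ham(S^2)$.

\begin{theorem}\label{thm:center}
Let $G \leqslant \Ham(S^2)$, and let $f$ be a central element of $G$ of infinite order. Then there is a finite-index subgroup $G_0 \leqslant G$ and a power of $f$ in $G_0$ that has infinite order in the abelianization of $G_0$.
\end{theorem}

Farb asked whether finite-index subgroups of mapping class groups can act faithfully on surfaces \cite[Section 6]{farb}. Franks and Handel \cite{FH12} studied area-preserving actions on the sphere. They showed that such a faithful action in genus $g$ would force the mapping class groups of bordered surfaces of each smaller genus to have finite-index subgroups with infinite abelianization. This is contrary to a conjecture of Ivanov when $g \geq 4$, and it is no restriction when $g=3$. Theorem~\ref{thm:center} gives an unconditional answer, which also covers Torelli groups.

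\begin{corollary}\label{cor:torelli}
The following groups do not embed in $\Ham(S^2)$:
\begin{enumerate}
\item the fundamental group of an oriented circle bundle with nonzero Euler number over a closed oriented surface of positive genus;
\item any finite-index subgroup of the Torelli group or of the mapping class group of a closed surface of genus $g \geq 3$.
\end{enumerate}
\end{corollary}

\p{Other actions} We use area to produce finite orbits of annuli and to turn fixed prime ends into fixed points. We use genus zero mainly in order to quote a structure theorem of Franks and Handel. Our methods therefore leave the following open.

\begin{question}
Let $\Sigma$ be a closed surface. If $n$ is large in terms of $\Sigma$, does every smooth action of $B_n$ on $\Sigma$ have cyclic image?
\end{question}

\p{Prior results} Area-preserving actions of non-uniform lattices on surfaces were studied by Polterovich \cite{polterovich} and Franks--Handel \cite{FH03} by means of distortion. Brown--Fisher--Hurtado \cite{BFH} treated cocompact lattices with no assumption on area. Franks--Handel \cite{FHtriv} showed that the mapping class group of a closed surface of large genus acts trivially on $S^2$ by diffeomorphisms. Chen--Lanier \cite{chenlanier} extended this to homeomorphisms and to all genera $g \geq 3$. Both proofs use torsion.

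The closest earlier work is \cite{FH12}. There it is shown that an infinite, finitely generated group centralizing an infinite-order element of $\Ham(S^2)$ virtually maps onto $\Z$. This conclusion is satisfied by $B_n$ and by its commutator subgroup. For diffeomorphisms that are both analytic and area-preserving, Franks--Handel \cite{FHan} proved that such centralizers are virtually abelian, which already excludes faithful actions of braid groups in that class. To our knowledge, for no large $n$ was it known whether $B_n$ embeds in $\Ham(S^2)$.

Salter--Tshishiku \cite{ST} and Chen \cite{chen} showed that large braid groups cannot be realized by diffeomorphisms or by homeomorphisms of the marked disk. In those theorems the invariant finite set and the induced mapping classes are prescribed in advance. Here neither is given. From the first paper we take the use of Thurston stability, and from the second the use of centralizers of rotations.

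Theorem~\ref{thm:center} is a short deduction from \cite{FH12}, where homomorphisms of the same kind appear. The new point is to evaluate them on the central element. Central extensions with nonzero Euler class have served as obstructions for mapping class groups in the work of Kapovich--Leeb \cite{KL}, Bridson \cite{bridson}, and Putman \cite{putman}. Chen--Markovic \cite{CM} combined a related idea with rotation numbers to show that the Torelli group is not realized by area-preserving homeomorphisms.

\p{Idea of the proof} Our strategy is the one that Chen--Kordek--Margalit \cite{CKM} use for homomorphisms between braid groups. They sort a homomorphism by the Nielsen--Thurston type of the image of the central element $z$. Every braid commutes with $z$, so any structure canonically attached to this image is preserved by the whole group. If the image is periodic, then the roots of $z$ act as rotations, and a root that acts trivially collapses the homomorphism.

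We apply this with a dynamical trichotomy: $\rho(z)$ has finite order, or positive entropy, or infinite order and zero entropy. In the first case a square root of $z$ has exactly two fixed points. In the other two cases $B_n$ preserves a finite collection of disjoint continua, which plays the role of a canonical reduction system. There is no bound on the size of this collection, and $B_n$ may permute it in a complicated way. The main step is to show that one of two commuting copies of the commutator subgroup of $B_6$ must nevertheless fix a point of the sphere. Thurston stability then finishes the proof.

\section{Setup and overview}\label{sec:setup}

In this section we fix notation, state the two theorems of Franks and Handel that we need, and outline the argument. We write $\mu$ for the area measure on $S^2$. A \emph{fixed point} of a group is a point fixed by all of its elements.

\p{Braids} We write $B_n'$ for the commutator subgroup of $B_n$, and we set $\Gamma = B_6'$. We use the following facts.
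\begin{enumerate}
\item[(B1)] For $n \geq 5$ and $i \neq j$, the normal closure of $\sigma_i\sigma_j^{-1}$ in $B_n$ is $B_n'$. So a homomorphism that identifies two standard generators has cyclic image \cite{lin,CKM}.
\item[(B2)] The group $\Gamma$ is finitely generated and perfect \cite{GL}.
\item[(B3)] Every homomorphism from $\Gamma$ to the symmetric group on five letters is trivial \cite[Theorem A]{lin}. In particular $A_5$ is not a quotient of $\Gamma$.
\end{enumerate}
In $B_{12}$, let $\alpha = \sigma_1\sigma_2\cdots\sigma_{11}$. Then $\alpha\sigma_i\alpha^{-1} = \sigma_{i+1}$ for $i \leq 10$, and $z = \alpha^{12}$ generates the center.

\p{Cell systems} A \emph{cell} is a nonempty, compact, connected subset of $S^2$ whose complement is nonempty and connected. A point is a cell, and the complement of any cell is an open disk. A \emph{cell system} is a finite, nonempty collection of pairwise disjoint cells. By Moore's theorem, collapsing each member of a cell system to a point gives a sphere.

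\p{Zero entropy} An open annulus $A \subset S^2$ has two complementary components, and both are cells. We compactify $A$ to a closed annulus $A_c$ by adding a circle at each end. This is the circle of tangent directions if the corresponding cell is a point, and the circle of prime ends otherwise. A diffeomorphism of $S^2$ that preserves $A$ extends to a homeomorphism of $A_c$.

\begin{theorem}[Franks--Handel \cite{FH12}; see also \cite{FHan}]\label{thm:FHzero}
Suppose that $f \in \Ham(S^2)$ has infinite order, zero topological entropy, and at least three fixed points. Let $\mathcal A$ be the set of maximal $f$-invariant open annuli in $S^2 \setminus \Fix(f)$.
\begin{enumerate}
\item The elements of $\mathcal A$ are pairwise disjoint, and their union is dense in $S^2 \setminus \Fix(f)$.
\item For $A \in \mathcal A$, the rotation number of $f$ is defined at every point of $A_c$, and it is a continuous, nonconstant function $A_c \to \R/\Z$.
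\end{enumerate}
\end{theorem}

Only the first statement is used for Theorem~\ref{thm:main}.

\p{A fixed point theorem} Let $D$ be the closed disk.

\begin{theorem}[Franks--Handel {\cite[Theorem 1.1]{FH09}}]\label{thm:FHfix}
Let $G$ be a group of orientation-preserving homeomorphisms of $D$, and let $g$ be central in $G$. Suppose that $\Fix(g) \cap \partial D$ is a finite set with more than two points, each of which is attracting or repelling for $g : D \to D$. If $G$ fixes each of these points, then $G$ has a fixed point in the interior of $D$.
\end{theorem}

\p{Outline} The rest of the paper has two parts. The first part does not involve the center. In Section~\ref{sec:stab} we show that an action of $\Gamma$ with a fixed point is trivial. In Sections~\ref{sec:disks} and~\ref{sec:systems} we find such a fixed point when $\Gamma \times \Gamma$ preserves a cell or a cell system.

The second part carries out the trichotomy. Section~\ref{sec:finite} treats the case where $\rho(z)$ has finite order, and Section~\ref{sec:infinite} produces an invariant cell system when it has infinite order. We prove Theorem~\ref{thm:main} and Corollary~\ref{cor:boundary} in Section~\ref{sec:proof}, and we prove Theorem~\ref{thm:center} and Corollary~\ref{cor:torelli} in Section~\ref{sec:center}.

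\section{Actions with a fixed point}\label{sec:stab}

Each case of the main theorem ends with an application of the following proposition.

\begin{proposition}\label{prop:stab}
An action of $\Gamma$ on $S^2$ by $C^1$ diffeomorphisms that has a fixed point is trivial.
\end{proposition}

We first deal with the derivative at the fixed point.

\begin{lemma}\label{lem:linear}
Every homomorphism $\Gamma \to \mathrm{GL}_2(\R)$ is trivial.
\end{lemma}

\begin{proof}
Since $\Gamma$ is perfect, it suffices to show that every homomorphism $\psi : \Gamma \to \mathrm{PSL}_2(\R)$ is trivial.

The elements $\sigma_i\sigma_j^{-1}$ with $|i-j|>1$ are all conjugate in $B_6$. Each commutes with a generator of $B_6$, so any conjugating element can be adjusted to lie in $\Gamma$. Hence these elements are conjugate in $\Gamma$, and by (B1) each has normal closure $\Gamma$ in $\Gamma$.

Let $a = \psi(\sigma_1\sigma_5^{-1})$ and $c = \psi(\sigma_3\sigma_5^{-1})$. Then $a$ and $c$ commute, and $a^{-1}$, $c$, and $ac^{-1}$ are all conjugate to $a$. Suppose that $a \neq 1$. Being conjugate to its inverse, $a$ is hyperbolic or has order two. Its centralizer is then a one-parameter subgroup, in which the only conjugates of $a$ are $a^{\pm 1}$. So $ac^{-1}$ is $1$ or $a^2$, and neither is conjugate to $a$. Thus $a=1$, and $\psi$ is trivial.
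\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stab}]
Thurston's stability theorem \cite{thurston} concerns a finitely generated group with no nontrivial homomorphism to $\R$, acting on a connected manifold by $C^1$ diffeomorphisms. It says that the action is trivial if there is a fixed point at which all derivatives are the identity. The hypotheses hold by (B2) and Lemma~\ref{lem:linear}.
\end{proof}

\section{Invariant circles and invariant cells}\label{sec:disks}

In this section we find a fixed point when a single cell is preserved.

\begin{proposition}\label{prop:cell}
Let $H_1$ and $H_2$ be perfect groups. Suppose that $H_1 \times H_2$ acts on $S^2$ by homeomorphisms that preserve $\mu$ and preserve a cell $K$. Then $H_1$ or $H_2$ has a fixed point in $S^2$.
\end{proposition}

The proof passes through the circle of prime ends. The next lemma is close to an argument of Parwani \cite{parwani}.

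\begin{lemma}\label{lem:circle}
Let $H_1$ and $H_2$ be perfect groups. If $H_1 \times H_2$ acts on the circle by homeomorphisms, then $H_1$ or $H_2$ has a fixed point.
\end{lemma}

\begin{proof}
The action preserves orientation because the groups are perfect. If $H_1$ has a finite orbit, then it acts on that orbit through a cyclic group, and so it fixes the orbit pointwise.

Otherwise $H_1$ has a unique minimal set $C$, which is the circle or a Cantor set \cite{ghys}. By uniqueness $H_2$ preserves $C$. Collapse the closure of each complementary interval of $C$ to a point. We obtain an action of $H_1 \times H_2$ on a circle on which $H_1$ acts minimally. The fixed set of an element of $H_2$ on this circle is closed and $H_1$-invariant, so it is empty or everything. Thus the image of $H_2$ acts freely, and by H\"older's theorem it is abelian. It is therefore trivial, and so $H_2$ fixes $C$ pointwise.
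\end{proof}

The last step in the following proof is a classical argument of Cartwright--Littlewood \cite{CL}; see \cite{mather} for the theory of prime ends.

\begin{proof}[Proof of Proposition~\ref{prop:cell}]
We may assume that $K$ is not a point. Then $H_1 \times H_2$ acts on the circle of prime ends of the disk $U = S^2 \setminus K$. By Lemma~\ref{lem:circle} one factor, say $H_1$, fixes a prime end $e$.

Represent $e$ by a chain of cross-cuts $\gamma_j$ whose diameters tend to zero. After passing to a subsequence, the $\gamma_j$ converge to a point $x \in \partial U$. Let $U_j$ be the component of $U \setminus \gamma_j$ that determines $e$. The $U_j$ are nested and have empty intersection, so $\mu(U_j) \to 0$.

We claim that $H_1$ fixes $x$. Suppose that $h \in H_1$ and $h(x) \neq x$. For large $j$ the cross-cuts $\gamma_j$ and $h(\gamma_j)$ are disjoint. Since $h$ fixes $e$, the sets $U_j$ and $h(U_j)$ intersect. Hence either their union is $U$, or one of them contains the other together with a nonempty open set disjoint from it. The first is impossible once $2\mu(U_j) < \mu(U)$. The second is impossible because the two sets have equal area. This proves the claim.
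\end{proof}

\section{Invariant cell systems}\label{sec:systems}

We now allow the group to permute several cells. This section is purely topological, and no invariant measure is assumed.

\begin{proposition}\label{prop:system}
Let $H_1$ and $H_2$ be copies of $\Gamma$. Suppose that $H = H_1 \times H_2$ acts on $S^2$ by homeomorphisms and preserves a cell system $\K$. Then either $H$ preserves each member of $\K$, or one of $H_1$ and $H_2$ has a fixed point in $S^2$.
\end{proposition}

We will show that if $H$ permutes $\K$ nontrivially, then one factor contains a partial pseudo-Anosov map on a subsurface where the other factor is homotopically trivial. The next lemma turns this into a fixed point. It adapts to marked spheres the argument that Franks and Handel use in their proof of Morita's theorem \cite{FH09}.

In the statement, $R$ is a possibly empty multicurve and $Y$ is regarded as a punctured sphere. The group $\Mod(Y)$ is allowed to permute the punctures.

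\begin{lemma}\label{lem:pA}
Let $P \subset S^2$ be finite, let $R$ be a multicurve in $S^2 \setminus P$, and let $Y$ be a component of $S^2 \setminus (P \cup R)$. Let $N$ be a group of orientation-preserving homeomorphisms of $(S^2,P)$, and let $g$ be an orientation-preserving homeomorphism of $(S^2,P)$ that commutes with $N$. Suppose that $g$ and $N$ preserve $R$ and $Y$ up to isotopy, that $g$ induces a pseudo-Anosov element of $\Mod(Y)$, and that $N$ induces the trivial subgroup of $\Mod(Y)$. Then $N$ has a fixed point in $S^2 \setminus P$.
\end{lemma}

\begin{proof}
Since $Y$ carries a pseudo-Anosov map, $|P| \geq 4$. Make each point of $P$ a cone point of order 3. The resulting orbifold is $\Hy/\pi$ for a cocompact Fuchsian group $\pi$. Every homeomorphism of $(S^2,P)$ lifts to $\Hy$. Each lift is a quasi-isometry and extends to a homeomorphism of the closed disk $D = \Hy \cup \partial \Hy$. An isotopy relative to $P$ lifts to an isotopy that moves points a bounded distance, and so it does not change the boundary values.

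Realize $R$ by geodesics. Let $\tilde Y$ be the closure of one component of the preimage of $Y$, and let $\Lambda \subset \partial D$ be its limit set. We proceed in four steps.

\medskip

\noindent \emph{Step 1: Lifting $N$.} Each $h \in N$ is isotopic relative to $P$ to a homeomorphism that is the identity on $Y$. So $h$ has a lift $\tilde h$ that fixes $\Lambda$ pointwise. This lift is unique, since $\Lambda$ is infinite and a nontrivial element of $\pi$ fixes at most two points of $\partial D$. Hence the lifts form a group $\tilde N$. Any lift of a power of $g$ that preserves $\Lambda$ conjugates $\tilde h$ to a lift of $h$ that fixes $\Lambda$ pointwise. It therefore commutes with $\tilde N$.

\medskip

\noindent \emph{Step 2: Lifting $g$.} Isotope $g$ relative to $P$ to a map $\varphi$ that preserves $Y$ and is a pseudo-Anosov homeomorphism there, with stretch factor $\lambda$. Choose a periodic point $y$ of $\varphi$ in $Y$, so that $y \notin P \cup R$. After replacing $g$ by a power, $\varphi$ fixes $y$ and each stable and unstable prong at $y$. Let $\tilde y \in \tilde Y$ lie over $y$, let $\tilde \varphi$ be the lift that fixes $\tilde y$, and let $\tilde g$ be the corresponding lift of $g$. There are at least four prongs at $\tilde y$, and they converge to distinct points of $\Lambda$ (pass to a finite manifold cover and see \cite[Chapter 5]{CB}). So $\tilde g$ has at least four fixed points in $\Lambda$.

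Consider the singular Euclidean metric on the interior of $\tilde Y$ given by the invariant foliations. In its completion each boundary line of $\tilde Y$ becomes a point. All cone angles are at least $2\pi$, because the prongs at a point of $P$ are tripled in $\tilde Y$. So the completion is uniquely geodesic. The map $\tilde \varphi$ is affine and takes geodesics to geodesics. It multiplies their horizontal and vertical lengths by $\lambda$ and $\lambda^{-1}$, and so it cannot fix two points of the completion. Thus $\tilde y$ is the only fixed point of $\tilde \varphi$ in $\tilde Y$, and $\tilde \varphi$ preserves no boundary line of $\tilde Y$. This has two consequences.
\begin{enumerate}
\item[(a)] Every fixed point of $\tilde g$ in $\partial D$ lies in $\Lambda$. Indeed, any other point of $\partial D$ lies behind a unique boundary line of $\tilde Y$.
\item[(b)] No nontrivial $a \in \pi$ commutes with $\tilde g$. Indeed, such an $a$ commutes with $\tilde \varphi$, and so $\tilde \varphi$ preserves $a\tilde Y$. If $a\tilde Y \neq \tilde Y$, then $\tilde \varphi$ preserves the boundary line of $\tilde Y$ facing $a\tilde Y$. So $a\tilde Y = \tilde Y$, and $a\tilde y$ is a fixed point of $\tilde \varphi$ in $\tilde Y$. Hence $a\tilde y = \tilde y$, and $a=1$ since $y \notin P$.
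\end{enumerate}

\medskip

\noindent \emph{Step 3: The dynamics of $\tilde g$ near $\partial D$.} We first claim that $d(x,\tilde g x) \to \infty$ as $x$ leaves compact subsets of $\Hy$. If not, there are points $x_j$ with $d(x_j,\tilde g x_j)$ bounded and distinct elements $a_j \in \pi$ such that the points $a_j^{-1}x_j$ lie in one compact set. The maps $a_j^{-1}\tilde g a_j$ are lifts of $g$, and each moves a point of this compact set a bounded distance. There are only finitely many such lifts. So two of them agree, which contradicts (b).

Now let $\xi \in \partial D$ be fixed by $\tilde g$. Let $r : \R \to \Hy$ be a unit speed geodesic with $r(\infty) = \xi$, and let $\pr : D \to [-\infty,\infty]$ be the parameter of the orthogonal projection to $r$. The sets $N_t = \{\pr \geq t\}$ form a neighborhood basis at $\xi$. The quasi-geodesic $\tilde g(r[0,\infty))$ stays a bounded distance from $r$. By the claim, the continuous function
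\[
u(t) = \pr(\tilde g\, r(t)) - t
\]
tends either to $+\infty$ or to $-\infty$ as $t \to \infty$.

When $0 \leq \pr(x) < \infty$, the point $r(\pr x)$ is a coarse center of the triangle with vertices $r(0)$, $x$, and $\xi$. Quasi-isometries coarsely preserve centers. So there is a constant $C$ with
\[
\left| \pr(\tilde g x) - \pr(x) - u(\pr x) \right| \leq C
\]
for all $x \neq \xi$ sufficiently close to $\xi$. If $u \to +\infty$, then $\tilde g(N_t) \subset N_{t+1}$ for all large $t$. If $u \to -\infty$, then the same holds for $\tilde g^{-1}$. Thus $\xi$ is attracting or repelling for $\tilde g : D \to D$. In particular the fixed points of $\tilde g$ in $\partial D$ are isolated, and so there are finitely many.

\medskip

\noindent \emph{Step 4: The fixed point.} The element $\tilde g$ is central in $\langle \tilde g, \tilde N \rangle$ by Step 1, and this group fixes $\Fix(\tilde g) \cap \partial D$ pointwise by (a). By Steps 2 and 3 we may apply Theorem~\ref{thm:FHfix}. It gives a point $x \in \Hy$ fixed by $\tilde g$ and $\tilde N$. If $x$ lay over $P$, then $\tilde g$ would normalize the stabilizer of $x$ in $\pi$. Since $\tilde g$ preserves orientation, it would commute with this stabilizer, contrary to (b). So $x$ projects to a fixed point of $N$ in $S^2 \setminus P$.
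\end{proof}

In the next proof, a subgroup of $\Mod(Y)$ is \emph{irreducible} if it preserves no nonempty multicurve. We use two theorems of Ivanov \cite[Chapter 7]{ivanov}: an infinite normal subgroup of an irreducible group is irreducible, and an infinite irreducible group contains a pseudo-Anosov element. We also use McCarthy's theorem that the centralizer of a pseudo-Anosov element is virtually cyclic \cite{mccarthy}.

\begin{proof}[Proof of Proposition~\ref{prop:system}]
Collapse each member of $\K$ to a point. We obtain an action of $H$ on a sphere that preserves a finite set $P$. It preserves orientation since $H$ is perfect. We must show that $H$ fixes $P$ pointwise or that some $H_i$ has a fixed point outside $P$. If $|P| \leq 3$ the former holds since $H$ is perfect, so assume that $|P| \geq 4$.

Let $R$ be a multicurve in the complement of $P$, possibly empty, that is maximal among those preserved by $H$ up to isotopy. The dual graph of $R$ is a finite tree $T$. The group $H$ preserves the center of $T$ and has no subgroup of index two, so it fixes a vertex. Each fixed vertex is a punctured sphere $Y$, and it comes with a homomorphism $H \to \Mod(Y)$. The image is irreducible by the maximality of $R$.

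Suppose that this homomorphism is trivial for every fixed vertex. Then each neighbor of a fixed vertex is fixed, and so every vertex of $T$ is fixed. Each point of $P$ is a puncture of some vertex, and hence $H$ fixes $P$ pointwise.

We may therefore assume that the homomorphism is nontrivial for some fixed vertex $Y$. Let $\bar H_i$ be the image of $H_i$ in $\Mod(Y)$. A finite subgroup of $\Mod(Y)$ is isomorphic to a subgroup of $\mathrm{SO}(3)$, and the only nontrivial finite perfect subgroup of $\mathrm{SO}(3)$ is $A_5$. By (B2) and (B3), each $\bar H_i$ is trivial or infinite. Say that $\bar H_1$ is infinite.

Since $\bar H_1$ is normal in the image of $H$, it contains a pseudo-Anosov element. Let $g \in H_1$ map to it. The group $\bar H_2$ centralizes this element, and so it is virtually cyclic. An infinite virtually cyclic group maps onto $\Z$ or onto the infinite dihedral group, and so it is not perfect. Hence $\bar H_2$ is finite, and therefore trivial. Lemma~\ref{lem:pA}, applied to $g$ and the image of $H_2$, gives a fixed point of $H_2$ outside $P$.
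\end{proof}

\section{Center of finite order}\label{sec:finite}

Here we treat the periodic case, which needs neither an invariant measure nor analyticity.

\begin{proposition}\label{prop:finite}
Let $\rho : B_{12} \to \Diff(S^2)$ be a homomorphism. If $\rho(z)$ has finite order, then $\rho$ has cyclic image.
\end{proposition}

\begin{proof}
Let $\tau = \alpha^6$, so that $\tau^2 = z$. Conjugation by $\tau$ interchanges $\sigma_i$ and $\sigma_{i+6}$ for $1 \leq i \leq 5$. If $\rho(\tau)$ is trivial, then $\rho(\sigma_1) = \rho(\sigma_7)$, and we are done by (B1).

Otherwise $\rho(\tau)$ is a nontrivial orientation-preserving homeomorphism of finite order. It is conjugate to a rotation \cite{CK}, and so it has exactly two fixed points. Define $\delta : B_6 \to B_{12}$ by $\delta(\sigma_i) = \sigma_i\sigma_{i+6}$. The image of $\delta$ commutes with $\tau$, and so it preserves this pair of points. The perfect group $\delta(\Gamma)$ fixes both. By Proposition~\ref{prop:stab} it acts trivially.

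In particular $\delta(\sigma_1\sigma_2^{-1})$ lies in the kernel of $\rho$, that is,
\[
\rho(\sigma_1\sigma_2^{-1}) = \rho(\sigma_8\sigma_7^{-1}).
\]
The element $\rho(\sigma_3)$ commutes with the right-hand side and with $\rho(\sigma_1)$, hence with $\rho(\sigma_2)$. The braid relation now gives $\rho(\sigma_2) = \rho(\sigma_3)$, and (B1) completes the proof.
\end{proof}

\section{Center of infinite order}\label{sec:infinite}

We next attach to a diffeomorphism of infinite order a substitute for the canonical reduction system. There is one version for each hypothesis of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:crs}
If $f \in \Ham(S^2)$ has infinite order, then the centralizer of $f$ in $\Ham(S^2)$ preserves a cell system.
\end{proposition}

\begin{proposition}\label{prop:crsan}
If $f \in \Diff(S^2)$ is real-analytic and nontrivial, then the centralizer of $f$ in $\Diff(S^2)$ preserves an embedded circle, a cell system consisting of points, or a cell system consisting of closed disks.
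\end{proposition}

For the first proposition we need the following consequence of Katok's work, which is used in the same way in \cite{FH12}.

\begin{lemma}\label{lem:katok}
If $f \in \Ham(S^2)$ has positive topological entropy, then $f$ has a hyperbolic periodic point whose orbit under the centralizer of $f$ is finite.
\end{lemma}

\begin{proof}
A $C^2$ surface diffeomorphism with positive entropy has a hyperbolic periodic point \cite{katok}. Let $x_0$ be such a point, of period $q$. Let $X$ be the set of $x \in \Fix(f^q)$ at which $Df^q$ has the same trace as at $x_0$. This set is closed and invariant under the centralizer. Since the determinant is 1, each point of $X$ is hyperbolic and hence isolated in $\Fix(f^q)$. So $X$ is finite.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:crs}]
If $f$ has positive entropy, we use the finite orbit from Lemma~\ref{lem:katok}. The set $\Fix(f)$ is nonempty by the Lefschetz theorem, and if it is finite we use it. In the remaining case Theorem~\ref{thm:FHzero} applies.

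The collection $\mathcal A$ is nonempty, and the centralizer permutes it and preserves area. Since the annuli are disjoint, there is a largest area among them, and it is attained by finitely many annuli $A_1,\dots,A_r$. Consider the $2r$ cells that are complementary components of the $A_i$. Let $\K$ consist of those that are minimal under inclusion. The centralizer preserves $\K$.

It remains to check that distinct members of $\K$ are disjoint. This is clear for the two sides of one annulus. For $i \neq j$, name the sides $K_i^\pm$ and $K_j^\pm$ so that $A_j \subset K_i^+$ and $A_i \subset K_j^+$. The set $A_i \cup K_i^-$ is connected and misses $A_j$, so it lies in $K_j^+$. Likewise $A_j \cup K_j^-$ lies in $K_i^+$. Thus neither $K_i^+$ nor $K_j^+$ is minimal, and $K_i^-$ and $K_j^-$ are disjoint.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:crsan}]
The set $\Fix(f)$ is a nonempty, compact, real-analytic set with empty interior. By the triangulation theorem of {\L}ojasiewicz \cite{loj} it is a finite graph. The points at which it is not a 1-manifold without boundary form a finite invariant set, and we are done if this set is nonempty. Otherwise $\Fix(f)$ is a finite disjoint union of circles. If there is one circle, then it is invariant. If there are several, then the innermost closed disks that they bound form an invariant cell system.
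\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We now assemble the pieces.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the restriction of $\rho$ to $B_{12}$ has cyclic image, then $\rho(\sigma_1) = \rho(\sigma_2)$, and $\rho$ has cyclic image by (B1). So we may assume that $n=12$.

Let $H_1$ and $H_2$ be the commutator subgroups of $\langle \sigma_1,\dots,\sigma_5 \rangle$ and $\langle \sigma_7,\dots,\sigma_{11} \rangle$. These are commuting copies of $\Gamma$, and so $H = H_1 \times H_2$ acts on $S^2$. If some $H_i$ has a fixed point, then it acts trivially by Proposition~\ref{prop:stab}. In that case $\sigma_1\sigma_2^{-1}$ or $\sigma_7\sigma_8^{-1}$ lies in the kernel, and $\rho$ has cyclic image by (B1). There are three cases.

\bigskip

\noindent \emph{Case 1: $\rho(z)$ has finite order.} This is Proposition~\ref{prop:finite}.

\bigskip

\noindent \emph{Case 2: $\rho(z)$ has infinite order and $\rho$ preserves area.} The group $H$ commutes with $\rho(z)$, so by Proposition~\ref{prop:crs} it preserves a cell system. By Proposition~\ref{prop:system}, either some $H_i$ has a fixed point or $H$ preserves a cell. In the latter event Proposition~\ref{prop:cell} shows that some $H_i$ has a fixed point.

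\bigskip

\noindent \emph{Case 3: $\rho(z)$ has infinite order and $\rho$ is real-analytic.} We apply Proposition~\ref{prop:crsan} to $\rho(z)$. If it gives a cell system, we then apply Proposition~\ref{prop:system}. We find that some $H_i$ has a fixed point, or that $H$ preserves a circle or a closed disk. A group that preserves a closed disk preserves its boundary circle. By Lemma~\ref{lem:circle}, some $H_i$ has a fixed point on the invariant circle.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:boundary}]
Let $\rho$ be such a homomorphism. The surface $S$ contains a chain of 11 curves $c_1,\dots,c_{11}$, and $\sigma_i \mapsto T_{c_i}$ defines a homomorphism $B_{12} \to \Mod(S)$. By Theorem~\ref{thm:main} we have $\rho(T_{c_1}) = \rho(T_{c_2})$. All pairs of curves that intersect once are equivalent under $\Mod(S)$, and any two nonseparating curves are joined by a sequence of such pairs. So all twists about nonseparating curves have the same image. These twists generate $\Mod(S)$, and $\Mod(S)$ is perfect \cite[Chapters 4 and 5]{FM}. Hence $\rho$ is trivial.
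\end{proof}

\section{Central elements and subgroups of finite index}\label{sec:center}

In this last section we prove Theorem~\ref{thm:center} and Corollary~\ref{cor:torelli}. We begin by recalling the mean rotation number.

Suppose that $G_0 \leqslant \Ham(S^2)$ preserves an open annulus $A$ and each of its ends. Identify the universal cover of $A_c$ with $\R \times [0,1]$, and let $T$ be the unit translation that generates the deck group. Let $\tilde G_0$ be the group of all lifts of elements of $G_0$. For $\tilde g \in \tilde G_0$, the horizontal displacement of $\tilde g$ descends to a continuous function $\Delta_{\tilde g}$ on $A_c$. If $E \subset A$ is a $G_0$-invariant Borel set of positive area, then
\[
m_E(\tilde g) = \frac{1}{\mu(E)} \int_E \Delta_{\tilde g} \, d\mu
\]
defines a homomorphism $m_E : \tilde G_0 \to \R$ with $m_E(T) = 1$. By a theorem of Franks \cite{franks}, if $m_A(\tilde g) = 0$ then $g$ has a fixed point in $A$.

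\begin{proof}[Proof of Theorem~\ref{thm:center}]
In each of three cases we find a finite-index subgroup $G_0$ and a homomorphism $\chi$ from $G_0$ to $\R$ or $\R/\Z$ that takes a power of $f$ to an element of infinite order.

\bigskip

\noindent \emph{Case 1: $f$ has positive entropy.} Let $x$ be the hyperbolic periodic point from Lemma~\ref{lem:katok}, let $q$ be its period, and let $G_0$ be its stabilizer in $G$. For $g \in G_0$ the derivative $Dg_x$ commutes with $Df^q_x$, and so it preserves the unstable line. Let $\chi(g)$ be the logarithm of the absolute value of its eigenvalue on that line. Then $\chi(f^q) > 0$.

\bigskip

\noindent \emph{Case 2: $f$ has at most two periodic points.} An element of $\Ham(S^2)$ has at least two fixed points, by the Lefschetz theorem and Brouwer's plane translation theorem. So $f$ has exactly two, and it has no periodic points in the complementary annulus $A$. Let $G_0$ be the subgroup of $G$ that fixes both points. Then $m_A$ descends to a homomorphism $\chi : G_0 \to \R/\Z$. If $\chi(f)$ had finite order, then some positive power of $f$ would have a lift in the kernel of $m_A$. By the theorem of Franks, $f$ would have a periodic point in $A$, a contradiction.

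\bigskip

\noindent \emph{Case 3: $f$ has zero entropy and at least three periodic points.} After passing to a power, we may assume that $f$ has at least three fixed points. Let $A$ be one of the annuli from Theorem~\ref{thm:FHzero}. Its $G$-orbit consists of disjoint annuli of equal area, and so it is finite. Let $G_0$ be the subgroup of $G$ that preserves $A$ and each of its ends. After squaring $f$ if necessary, we have $f \in G_0$; we make no further use of the maximality of $A$.

Choose a lift $\tilde f$ of $f$. Its commutator with any element of $\tilde G_0$ is a power of $T$ in the kernel of $m_A$, and so $\tilde f$ is central in $\tilde G_0$. By the Birkhoff ergodic theorem, the limit
\[
r(x) = \lim_{k \to \infty} \frac{1}{k}\, \Delta_{\tilde f^k}(x)
\]
exists almost everywhere, and $m_E(\tilde f)$ is the average of $r$ over $E$. Each element of $\tilde G_0$ commutes with $\tilde f$ and has bounded displacement, so $r$ is $G_0$-invariant. By Theorem~\ref{thm:FHzero}(2), $r$ is not almost everywhere constant. Choose $a \in \R$ so that $E_+ = \{r > a\}$ and $E_- = \{r \leq a\}$ both have positive area. The homomorphism $m_{E_+} - m_{E_-}$ vanishes on $T$, and so it descends to a homomorphism $\chi : G_0 \to \R$. We have $\chi(f) > 0$.
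\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torelli}]
Let $\Pi$ be a group as in the first statement, and let $t$ be the class of the fiber. A finite-index subgroup $\Pi_0$ of $\Pi$ is again the fundamental group of an oriented circle bundle over a closed surface, with Euler number $e \neq 0$. Its fiber is a nontrivial power $t^d$, and it has a relation $\prod [a_i,b_i] = t^{de}$. So every power of $t$ that lies in $\Pi_0$ has finite order in the abelianization of $\Pi_0$. Since $t$ is central and has infinite order, Theorem~\ref{thm:center} shows that $\Pi$ does not embed in $\Ham(S^2)$.

For the second statement, choose a subsurface $S'$ of genus $g-1$ with one boundary component. The group $\Mod(S')$ injects into the mapping class group of the closed surface. The kernel of the map obtained by capping $\partial S'$ with a disk is the fundamental group of the unit tangent bundle of a closed surface of genus $g-1$ \cite[Section 4.2]{FM}. This kernel acts trivially on $H_1(S';\Z)$, and so it lies in the Torelli group. The Euler number of the bundle is $4-2g \neq 0$. Thus any finite-index subgroup of the Torelli group or of the mapping class group contains a group as in the first statement.
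\end{proof}

\end{document}
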